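\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\def\pf{\noindent{\bf Proof.\ \,}}
\def\eop{\hfill$\square$\medskip}
\def\FF{{\mathbb F}}
\def\ZZ{{\mathbb Z}}
\def\RR{{\mathbb R}}
\def\ep{\varepsilon}
\def\Tr{\mathrm{Tr}}
\def\refpp#1{(\ref{#1})}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{de}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}

\begin{document}

\begin{center}
{\LARGE A rank 64 lattice of record packing density}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
To each totally singular subspace $W$ of a half spin module for
$\Omega^+(12,2)$ corresponds an even overlattice $K(W)$ of the rank 64
Barnes--Wall lattice. We exhibit a $W$ for which $K(W)$ has minimum norm 8
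and determinant $2^{12}$. Its center density is $2^{26}$, about $1.56$ times
the record for sphere packings in dimension 64, held since the late 1990s by a
lattice of Nebe. Its kissing number is $311389056$. We prove that no even
lattice of level 2, rank 64 and minimum norm 8 has smaller determinant. Dense
packings in dimensions 60 through 63 and 65 follow. No computer is needed for
the proofs.
\end{abstract}

\tableofcontents

\section{Introduction}

How small can the determinant of a lattice be, once its rank $n$ and minimum
norm $\mu$ are fixed? This is the lattice packing problem. Lattices are compared
by their {\it center density} $\delta=(\mu/4)^{n/2}/\sqrt{\det}$. Several of the
best known examples are extremal even unimodular lattices. Griess \cite{gr72}
used polarizations of the Leech lattice to build even unimodular lattices of rank
72, and asked whether one of them has minimum norm 8. Nebe \cite{ne72} found one,
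and it is the densest known packing in dimension 72. Extremal lattices of minimum
norm 8 are also known in ranks 80 and 88 \cite{bn,sak}.

In rank 64, an even unimodular lattice has minimum norm at most 6, and better
packings come from lattices of larger determinant. The Barnes--Wall lattice
$BW_{64}$ \cite{bw} has minimum norm 8, determinant $2^{32}$ and $\delta=2^{16}$.
Elkies' Mordell--Weil lattice \cite{elk} has $\delta\approx 2^{24.72}$. The
densest packing in the tables \cite{cohn,cat}, lattice or not, is Nebe's extremal
3-modular lattice $Ne_{64}$ \cite{ne98,ne99}. It has minimum norm 12, determinant
$3^{32}$ and $\delta=3^{16}=43046721$.

We construct an even lattice $K$ of rank 64, minimum norm 8 and determinant
$2^{12}$ \refpp{main}. Thus
$$\delta(K)=2^{26}=67108864,$$
and the lower bound for Hermite's constant $\gamma_{64}$ rises from
$4\sqrt3\approx6.928$ to $2^{45/16}\approx7.025$. The lattice $K$ contains
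$BW_{64}$ with index 1024. In other words, 1024 translates of the Barnes--Wall
packing fit together without overlap.

The discriminant group of $BW_{64}$ is a half spin module. We show that a coset
which contains a short vector is annihilated by some Clifford multiplication
\refpp{short}. The problem is then to find a large totally singular subspace on
which all Clifford multiplications by nonzero vectors are injective. We write one
down over the field of $2^{10}$ elements \refpp{regular}.

The determinant $2^{12}$ is the least possible for an even lattice of level 2,
rank 64 and minimum norm 8 \refpp{optimal}. The kissing number of $K$ is more than
twice that of $Ne_{64}$ \refpp{kiss}, and $K$ has index 64 in an extremal even
unimodular lattice \refpp{extremal}. We end with packings in a few neighboring
dimensions. We do not prove that $K$ is the densest of all rank 64 lattices, and
the existence of extremal even unimodular lattices with minimum norm 10 is not
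settled here.

Some ingredients come from earlier work. The tensor description of Barnes--Wall
lattices is that of Nebe, Rains and Sloane \cite{nrs}. The action of the
extraspecial group on these lattices is studied in \cite{bwy}. Lemma \refpp{gap}
is known, and is reproved because the argument is short. Our coordinates in
Section 4 were suggested by the automorphism of order 33 of Elkies' curve
$y^2+y=x^3+t^{33}$.

\section{Even overlattices of $BW_{64}$}

The {\it norm} of a vector $v$ is $(v,v)$. We write $\mu(L)$ for the minimum norm
of a lattice $L$, and $L^*$ for its dual.

\begin{nota}\label{bw}
In $\RR^2$, let $a:=(1,1)$ and $b:=(\sqrt2,0)$. For $I\subseteq\{1,\dots,6\}$, let
$b_I\in(\RR^2)^{\otimes6}$ be the tensor with $b$ in the positions belonging to
$I$ and $a$ in the others. We use $\frac18$ times the standard inner product on
$(\RR^2)^{\otimes 6}$, so that
$$(b_I,b_J)=(\sqrt2)^{\,6-|I\triangle J|}.$$
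For $\ep\in\ZZ/2\ZZ$, let $B_\ep$ be the rank 64 lattice with basis
$$b_I\quad(|I|\equiv\ep),\qquad\qquad \sqrt2\,b_I\quad(|I|\not\equiv\ep).$$
Both $B_0$ and $B_1$ are copies of $BW_{64}$ \cite{nrs}. We have
$2B_\ep\le\sqrt2B_{\ep+1}\le B_\ep$. Define
$$S_\ep:=B_\ep/\sqrt2B_{\ep+1},\qquad S:=S_0\oplus S_1,$$
and write $[v]\in S_\ep$ for the class of $v\in B_\ep$. The 32 classes
$s_I:=[b_I]$ with $|I|\equiv\ep$ are an $\FF_2$-basis of $S_\ep$.
\end{nota}

\begin{lem}\label{basic}
(i) $B_\ep$ is even, $\det(B_\ep)=2^{32}$ and
$B_{\ep+1}^*=\frac1{\sqrt2}B_\ep$.

(ii) The rule $Q([v]):=\frac12(v,v)\bmod2$ defines a nondegenerate quadratic form
of plus type on $S_\ep$. Explicitly, $Q(\sum x_Is_I)=\sum x_Ix_{I^c}$, where the
last sum is over unordered pairs $\{I,I^c\}$ of complementary sets.

(iii) $\mu(B_\ep)=8$.
\end{lem}
\pf
The formula for $(b_I,b_J)$ shows that $B_\ep$ is integral, that its basis
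vectors have norm 8 or 16, and that $(B_\ep,\sqrt2B_{\ep+1})\le2\ZZ$. It also shows
that, when $|I|\equiv|J|$, the integer $(b_I,b_J)$ is odd just for $J=I^c$. This
gives evenness and (ii). The Gram matrix of the $b_I$ is the sixth tensor power of
$\left(\begin{smallmatrix}\sqrt2&1\\1&\sqrt2\end{smallmatrix}\right)$, so has
determinant 1. Hence $\det(B_\ep)=2^{32}$. The inclusion
$\frac1{\sqrt2}B_\ep\le B_{\ep+1}^*$ is an equality since the determinants agree.

For (iii), define $B_\ep^{(d)}$ in the same way with $d$ tensor factors and the
standard inner product. We claim that $\mu(B_\ep^{(d)})\ge2^d$. This holds for
$B_0^{(0)}=\ZZ$ and $B_1^{(0)}=\sqrt2\ZZ$. A nonzero vector of $B_\ep^{(d)}$ has the
form
$$u\otimes a+u'\otimes b=(u+\sqrt2u',\,u),\qquad
u\in B_\ep^{(d-1)},\ u'\in B_{\ep+1}^{(d-1)}.$$
Both components lie in $B_\ep^{(d-1)}$, and if one is 0, the other is
$\pm\sqrt2u'$. The claim follows by induction. So $\mu(B_\ep)\ge 2^6/8=8$, and the
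$b_I$ have norm 8.
\eop

We extend $Q$ to $S$ by the explicit formula in \refpp{basic}(ii).

\begin{nota}\label{group}
Let $X:=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and
$Z:=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$, and let $X_i,Z_i$ be
these maps applied to the $i$th tensor factor. They generate the extraspecial
group $E$ of order $2^{13}$, whose elements are the isometries
$\pm h_1\otimes\cdots\otimes h_6$ with $h_i\in\{1,X,Z,XZ\}$. Two elements of $E$ commute
or anticommute. The center is $\{\pm1\}$, and noncentral elements have trace 0.
Let $V:=E/\{\pm1\}\cong\FF_2^{12}$ and let $\bar g\in V$ be the image of $g\in E$.
Define
$$T_g:=\frac{1+g}{\sqrt2}.$$
\end{nota}

\begin{lem}\label{clifford}
(i) For $g\in E$, we have $T_gB_\ep\le B_{\ep+1}$. The group $E$ preserves $B_\ep$
and acts trivially on $S_\ep$.

(ii) The rule $\bar g\cdot[v]:=[T_gv]$ defines a bilinear product $V\times S\to S$,
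with $V\cdot S_\ep\subseteq S_{\ep+1}$.

(iii) If $i\in I$, then $\bar X_i\cdot s_I=s_{I\setminus\{i\}}$ and
$\bar Z_i\cdot s_I=0$. If $i\notin I$, then $\bar X_i\cdot s_I=0$ and
$\bar Z_i\cdot s_I=s_{I\cup\{i\}}$.
\end{lem}
\pf
On $\RR^2$, we have $T_Xa=\sqrt2a$, $T_Xb=a$, $T_Za=b$ and $T_Zb=\sqrt2b$. This gives
$T_gB_\ep\le B_{\ep+1}$ for the generators $g$, as well as the formulas in (iii).
Since $g=\sqrt2T_g-1$, each generator preserves $B_\ep$ and is trivial on $S_\ep$.
So the same holds for $E$. The identity
$$T_{gh}=T_g+gT_h-\sqrt2g$$
now shows that $T_gB_\ep\le B_{\ep+1}$ for all $g$, and that the induced map
$S_\ep\to S_{\ep+1}$ depends additively on $g$. Finally, $T_{-1}=0$.
\eop

\begin{nota}\label{kw}
For a subspace $W\le S_\ep$, define
$$K(W):=\Bigl\{\tfrac1{\sqrt2}\,v \ \Big|\ v\in B_\ep,\ [v]\in W\Bigr\}.$$
We write $W^\perp$ for the orthogonal space of $W$ in $S_\ep$.
\end{nota}

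\begin{prop}\label{over}
(i) $K(W)$ contains $B_{\ep+1}$ and has determinant $2^{32-2\dim W}$.

(ii) $K(W)^*=K(W^\perp)$, and $\sqrt2K(W)^*$ is even.

(iii) $K(W)$ is even if and only if $Q$ vanishes on $W$.
\end{prop}
\pf
By \refpp{basic}, $K(0)=B_{\ep+1}$ and $K(S_\ep)=B_{\ep+1}^*$. For $u,v\in B_\ep$, the
inner product of $u/\sqrt2$ and $v/\sqrt2$ is an integer just when $[u]$ and $[v]$
are orthogonal. The norm of $v/\sqrt2$ is an integer congruent to $Q([v])$
modulo 2. All three statements follow.
\eop

\section{Vectors of norm at most 12 in $BW_{64}$}

\begin{nota}\label{inv}
Choose one element from each pair $\pm g$ in $E$. These 4096 maps are an orthogonal
basis of the $64\times64$ real matrices under the form $\mathrm{tr}(g^th)$, and each
has norm 64. Each is symmetric or skew, according as its square is $1$ or $-1$.
So $64\cdot65/2=2080$ of them are symmetric. Let $\mathcal I$ be the set of the 2079
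noncentral symmetric ones.
\end{nota}

\begin{lem}\label{moment}
Let $v\in B_\ep$ have norm $m$.

(i) $\sum_{g\in\mathcal I}(v,gv)^2=63m^2$.

(ii) If $g\in E$ is a noncentral involution, then $T_gv$ has norm $m+(v,gv)$.
This number is divisible by 4, and is 0 or at least 8.
\end{lem}
\pf
(i) Parseval's identity for the matrix $vv^t$, in the basis \refpp{inv}, says that
the sum of $(v,gv)^2$ over the basis is $64m^2$. The central element contributes
$m^2$ and the skew elements contribute 0.

(ii) Only divisibility by 4 needs proof. The map $T_g$ is symmetric and
$T_g^2=\sqrt2T_g$. For $u,v\in B_\ep$, we get
$(T_gu,T_gv)=(u,\sqrt2T_gv)\in2\ZZ$. Therefore $x\mapsto Q(\bar g\cdot x)$ is additive
on $S_\ep$. Computing one tensor factor at a time, we find that
$(b_I,gb_I)\in\{0,\pm8\}$. So $T_gb_I$ has norm 0, 8 or 16, and this additive
function vanishes on a basis.
\eop

In the next lemma, (i) is a form of the classical description of the minimal
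vectors \cite{bw,bwy}. Part (ii) is a case of a theorem of Nebe on all Barnes--Wall
lattices; see \cite{chhy} for that theorem and extensions of it.

\begin{lem}\label{gap}
(i) If $v\in B_\ep$ has norm 8, its stabilizer in $E$ is elementary abelian of order
64. Its $E$-orbit consists of 64 mutually orthogonal pairs of opposite vectors.

(ii) $B_\ep$ has no vector of norm 10.
\end{lem}
\pf
(i) Apply \refpp{moment}(ii) to $g$ and $-g$, for $g\in\mathcal I$. We get
$(v,gv)\in\{0,\pm8\}$. By \refpp{moment}(i), $gv=\pm v$ for exactly 63 elements of
$\mathcal I$. For skew $g$, we have $(v,gv)=0$. So the stabilizer has order 64 and
the orbit is as stated. The stabilizer does not contain $-1$, so it embeds in $V$.

(ii) For such a vector $v$, we would have $(v,gv)\equiv2\pmod4$ for every
$g\in\mathcal I$. Then \refpp{moment}(i) gives $6300\ge4\cdot2079$, which is false.
\eop

\begin{prop}\label{short}
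Let $v\in B_\ep$ be nonzero, of norm at most 12. Then $gv=-v$ for some noncentral
involution $g\in E$. In particular, $\bar g\ne0$ and $\bar g\cdot[v]=0$.
\end{prop}
\pf
Suppose that there is no such $g$. By \refpp{gap}, $v$ has norm 12. By
\refpp{moment}(ii), applied to $h$ and $-h$,
$$(v,hv)\in\{0,\pm4\}\quad\hbox{for every noncentral involution }h\in E.\eqno(*)$$
By \refpp{moment}(i), there is a noncentral involution $g$ with $(v,gv)=-4$. Let
$w:=T_gv$ and $w':=T_{-g}v$. These vectors of $B_{\ep+1}$ have norms 8 and 16, and
$$gw=w,\qquad gw'=-w',\qquad w+w'=\sqrt2v.$$
The last equation shows that $[w]=[w']$.

Let $A$ be the stabilizer of $w$ in $E$. It is elementary abelian of order 64 and
contains $g$, so it preserves the eigenspaces of $g$. For $h\in A\setminus\{1,g\}$,
$$(v,hv)=4+\tfrac12(w',hw'),\qquad (v,ghv)=4-\tfrac12(w',hw').$$
Both numbers are at most 4, by $(*)$. Hence $(w',hw')=0$.

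Take $k\in E$ which anticommutes with $g$, and let $u:=kw$. Then $u$ has norm 8,
$[u]=[w']$, and $A$ acts on $\RR u$ by a character $\chi$ with $\chi(g)=-1$. The
orthogonal projection $p:=\frac1{64}\sum_{h\in A}\chi(h)h$ has trace 1, so its image
is $\RR u$. Therefore
$$\frac{(u,w')^2}8=(w',pw')=\frac{16+16}{64}.$$
Replacing $k$ by $-k$ if necessary, we have $(u,w')=2$. Now $(w'-u)/\sqrt2$ lies in
$B_\ep$ and has norm $(16+8-4)/2=10$. This contradicts \refpp{gap}(ii).
\eop

\begin{de}\label{defreg}
A subspace $W\le S_\ep$ is {\it regular} if $Q$ vanishes on $W$ and $z\cdot x\ne0$ for
all nonzero $z\in V$ and all nonzero $x\in W$.
\end{de}

\begin{coro}\label{crit}
If $W$ is regular, then $K(W)$ is an even lattice of minimum norm 8.
\end{coro}
\pf
Let $v\in B_\ep$ be nonzero, with $[v]\in W$. If $[v]=0$, then $v\in\sqrt2B_{\ep+1}$
has norm at least 16. If $[v]\ne0$, the norm of $v$ exceeds 12 by \refpp{short},
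and is divisible by 4 because $Q([v])=0$. In both cases $v/\sqrt2$ has norm at least
8. Norm 8 occurs in $B_{\ep+1}$.
\eop

\section{A regular subspace of dimension 10}

We begin with a second model of $V$, $S$ and $Q$.

\begin{nota}\label{model}
Let $F:=\FF_{1024}$ and let $\Tr$ be the trace from $\FF_{32}$ to $\FF_2$. A {\it word}
is an element $w=(w_0,\dots,w_5)$ of $\{0,1\}^6$. Let $w^{(i)}$ be $w$ with entry $i$
changed, and let $\bar w$ be $w$ with all entries changed. Define
$$\sigma w:=(1-w_4,\ w_0,\ w_1,\ w_2,\ w_3,\ 1-w_5).$$
Then $\sigma$ preserves the parity of the weight of a word, and $\sigma^5w=\bar w$. Let
$$S':=\{x:\{0,1\}^6\to F\mid x(\sigma w)=x(w)^2\hbox{ for all }w\}.$$
A $\sigma$-orbit of length $l$ contributes a copy of $\FF_{2^l}$, so $S'$ has dimension 64
over $\FF_2$. It is the direct sum of the subspaces $S'_0$ and $S'_1$ of functions
supported on the even and on the odd words.

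Let $V':=F\oplus\FF_4$. For $z=(e,f)\in V'$ and $0\le i\le4$, put
$$c_i(w):=\begin{cases}e^{2^i}&\hbox{if }w_i=1,\\ e^{2^{i+5}}&\hbox{if }w_i=0,\end{cases}
\qquad\quad
c_5(w):=\begin{cases}f&\hbox{if }w_5=1,\\ f^2&\hbox{if }w_5=0.\end{cases}$$
Finally, define $N(z):=\Tr(e^{33})+f^3$ and, for $x\in S'$,
$$(z\cdot x)(w):=\sum_{i=0}^5c_i(w)\,x(w^{(i)}),\qquad
Q'(x):=\sum_{\{w,\bar w\}}x(w)x(\bar w).$$
\end{nota}

\begin{lem}\label{same}
There are linear isomorphisms $V\to V'$ and $S\to S'$ which respect the products,
take $Q$ to $Q'$, and take $S_0,S_1$ to $S'_0,S'_1$ in some order.
\end{lem}
\pf
We check the hypotheses of \refpp{unique}.

The polar form of $N$ is the sum of the absolute traces of $e(e')^{32}$ and
$f(f')^2$, so is nondegenerate. The function $\Tr(e^{33})$ has $1+15\cdot33=496$ zeros on
$F$. Hence $N$ has $496+528\cdot3=2080$ zeros and is of plus type.

Let $\pi$ be the cycle $(0\,1\,2\,3\,4)$, fixing 5. Then
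$\sigma(w^{(i)})=(\sigma w)^{(\pi i)}$ and $c_{\pi i}(\sigma w)=c_i(w)^2$. So $z\cdot x\in S'$.
The product is $\FF_2$-bilinear and takes $S'_\ep$ to $S'_{\ep+1}$.

Note that $c_i(w)$ depends only on $w_i$, that $c_i(w)c_i(\bar w)$ does not depend on
$w$, and that $\sum_ic_i(w)c_i(\bar w)=N(z)$. In the expansion of $z\cdot(z\cdot x)$, the
terms with indices $(i,j)$ and $(j,i)$ cancel when $i\ne j$. Thus
$z\cdot(z\cdot x)=N(z)x$.

Since $\sigma$ permutes the pairs $\{w,\bar w\}$, we have $Q'(x)^2=Q'(x)$, so $Q'$ takes
values in $\FF_2$. It is 1 on the characteristic function of the $\sigma$-orbit
$\{010100,101011\}$. Next, $Q'(z\cdot x)$ is the sum of the terms
$$c_i(w)c_j(\bar w)\,x(w^{(i)})\,x(\bar w^{(j)})$$
over all triples $(w,i,j)$, where $(w,i,j)$ is identified with $(\bar w,j,i)$. The terms
with $i=j$ add up to $N(z)Q'(x)$. The others cancel in pairs: $(w,i,j)$ gives the same
term as $(w',j,i)$, where $w'\ne\bar w$ is $w$ with entries $i$ and $j$ changed. So
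$Q'(z\cdot x)=N(z)Q'(x)$.
\eop

\begin{nota}\label{w}
The {\it label} of a word $w$ is $\ell(w):=1+w_0+2w_1+4w_2+8w_3+16w_4$. Each of
$1,\dots,32$ is the label of one even word and one odd word. For $x\in S'_0$, write
$x_\ell$ for the value of $x$ at the even word with label $\ell$. Since
$\ell(\sigma w)=2\ell(w)-33w_4$, the condition which defines $S'_0$ is
$x_{2\ell}=x_\ell^2$, with subscripts modulo 33. The orbits of doubling are
$$\begin{array}{l}
(1,2,4,8,16,32,31,29,25,17),\qquad(3,6,12,24,15,30,27,21,9,18),\\[2pt]
(5,10,20,7,14,28,23,13,26,19),\qquad(11,22).
\end{array}$$
So $x_1,x_3,x_5\in F$ and $x_{11}\in\FF_4$ are free coordinates on $S'_0$. Define
$$W:=\{x\in S'_0\mid x_1=x_3^4,\ \ x_5=x_{11}=0\}.$$
This is an $\FF_2$-space of dimension 10. By \refpp{same}, we may regard it as a
subspace of $S_0$ or $S_1$.
\end{nota}

\begin{prop}\label{regular}
The subspace $W$ is regular.
\end{prop}
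\pf
Let $x\in W$ be nonzero and put $y:=x_3\ne0$. Since $\bar w=\sigma^5w$,
$$Q'(x)=\Tr(x_1^{33})+\Tr(x_3^{33})=\Tr\bigl((y^{33})^4\bigr)+\Tr(y^{33})=0.$$

Suppose that $z\cdot x=0$, where $z=(e,f)\ne0$. The values of $z\cdot x$ at the odd words
$010000$ and $001000$, which have labels 3 and 5, are
\begin{align*}
&e^{32}x_4+e^2x_1+e^{128}x_7+e^{256}x_{11}+e^{512}x_{19}+f^2x_3,\\
&e^{32}x_6+e^{64}x_7+e^4x_1+e^{256}x_{13}+e^{512}x_{21}+f^2x_5.
\end{align*}
Here $x_1=y^4$, $x_4=y^{16}$, $x_6=y^2$ and $x_{21}=y^{128}$, while
$x_5,x_7,x_{11},x_{13},x_{19}$ are 0. Therefore
\begin{align}
e^{32}y^{16}+e^2y^4+f^2y&=0,\tag{A}\\
e^{32}y^2+e^4y^4+e^{512}y^{128}&=0.\tag{B}
\end{align}
We show that (A) and (B) have no common solution with $y\ne0$ and $(e,f)\ne0$.

If $\zeta^{11}=1$, the substitution $(y,e,f)\mapsto(\zeta^3y,\zeta e,f)$ multiplies the left
sides by $\zeta^3$ and $\zeta^5$. If $\omega^3=1$, the substitution
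$(y,e,f)\mapsto(\omega y,\omega^2e,\omega^2f)$ multiplies them by $\omega^2$ and 1. As
$|F^\times|=3\cdot11\cdot31$, we may assume that $y\in\FF_{32}^\times$.

For this $y$, the solutions $(e,f)$ form a nonzero $\FF_2$-space which is stable under
$(e,f)\mapsto(e^{32},f^{32})$. This linear map has square 1, so it fixes a nonzero
solution. We may therefore assume that $e\in\FF_{32}$ and $f\in\FF_2$.

If $e=0$, then (A) gives $f=0$. So $e\ne0$, and the equations become
$$y^{-2}=e^3+e^{15},\qquad\quad f=ey^{15}+e^2y^3.$$
The first shows that $e\ne1$ and $y=(e^3+e^{15})^{15}$. Let $\alpha$ be a generator of
$\FF_{32}^\times$ with $\alpha^5=\alpha^2+1$. After applying a field automorphism, we have
$e=\alpha^k$ with $k\in\{1,3,5,7,11,15\}$. Using \refpp{f32}, we get the following table.
$$\begin{array}{c|ccccc}
e&e^3+e^{15}&y&ey^{15}&e^2y^3&f\\ \hline
\alpha&\alpha^{26}&\alpha^{18}&\alpha^{23}&\alpha^{25}&\alpha^{28}\\
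\alpha^3&\alpha^{11}&\alpha^{10}&\alpha^{29}&\alpha^{5}&\alpha^{20}\\
\alpha^5&\alpha^{18}&\alpha^{22}&\alpha^{25}&\alpha^{14}&\alpha^{2}\\
\alpha^7&\alpha^{28}&\alpha^{17}&\alpha^{14}&\alpha^{3}&\alpha^{22}\\
\alpha^{11}&\alpha^{22}&\alpha^{20}&\alpha&\alpha^{20}&\alpha^{12}\\
\alpha^{15}&\alpha^{4}&\alpha^{29}&\alpha^{16}&\alpha^{24}&\alpha^{5}
\end{array}$$
In no row does $f$ lie in $\FF_2$. This is a contradiction.
\eop

\begin{thm}\label{main}
Let $K:=K(W)$, with $W$ as in \refpp{w}. Then $K$ is an even lattice of rank 64,
minimum norm 8 and determinant $2^{12}$. Its center density is $2^{26}$.
\end{thm}
\pf
Use \refpp{over}(i), \refpp{crit} and \refpp{regular}. The center density is
$(8/4)^{32}/2^6$.
\eop

\begin{rem}\label{dual}
The dual $K^*=K(W^\perp)$ lies in $\frac1{\sqrt2}B_\ep$. By \refpp{basic} and \refpp{gap},
its nonzero norms are integers which are at least 4 and different from 5. The group
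$K^*/K\cong W^\perp/W$, with the norm modulo 2, is a nondegenerate quadratic space of
dimension 12 and plus type. The group $E$ preserves $K$ and each of its cosets in $K^*$.
\end{rem}

\section{Determinants and kissing numbers at level 2}

\begin{nota}\label{level}
In this section, $L$ is an even lattice of rank 64 with $\mu(L)\ge8$ whose level
divides 2, that is, $\sqrt2L^*$ is even. By \refpp{over}(ii), $K$ is an example. The
group $L^*/L$ is elementary abelian and carries the nondegenerate alternating form
$2(u,v)\bmod2$. So $\det(L)=2^{2s}$ for an integer $s$. Let $\kappa$ be the number of
norm 8 vectors in $L$, and let $n_i$ be the number of norm $i$ vectors in $L^*$.
\end{nota}

\begin{lem}\label{theta}
(i) We have
$$167936+23394n_1+3328n_2+316n_3+32n_4+n_5=4736\cdot2^s.$$

(ii) If $n_1=n_2=n_3=0$, then $300160+\kappa=2^{16-s}(300160+n_4)$.
\end{lem}
\pf
We use standard facts on modular forms of level 2 (compare \cite{queb}). Let
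$q:=\exp(2\pi i\tau)$, let $\eta$ be Dedekind's function and put
$$P:=\frac{\eta(\tau)^{16}}{\eta(2\tau)^8}=1-16q+\cdots,\qquad
t:=\frac{\eta(2\tau)^{24}}{\eta(\tau)^{24}}=q+24q^2+\cdots.$$
The forms $P^8t^j$, $0\le j\le8$, are a basis of the modular forms of weight 32 for
$\Gamma_0(2)$. This space contains $\theta:=\sum_{v\in L}q^{(v,v)/2}=1+\kappa q^4+\cdots$ and
$\theta^*:=\sum n_iq^i$. Write $\theta=P^8\sum\beta_jt^j$ and $\theta^*=P^8\sum\beta^*_jt^j$. The
transformation law of $\eta$ and Poisson summation give
$$P\Bigl(\frac{-1}{2\tau}\Bigr)=2^8\tau^4Pt,\qquad
t\Bigl(\frac{-1}{2\tau}\Bigr)=\frac1{2^{12}t},\qquad
\theta\Bigl(\frac{-1}{2\tau}\Bigr)=2^{32-s}\tau^{32}\theta^*.$$
Hence $\beta^*_{8-j}=2^{32+s-12j}\beta_j$. In particular,
$$\beta_5^*=2^{s-4}\beta_3,\qquad\beta_4^*=2^{s-16}\beta_4.\eqno(**)$$
The number $\beta_j$ is the residue of $\theta P^{-8}t^{-j-1}dt$ at $t=0$. So it is the
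coefficient of $q^j$ in $\theta G_j$, where
$$G_j:=\frac qt\frac{dt}{dq}\prod_{m\ge1}(1-q^m)^{24j-128}(1-q^{2m})^{64-24j}.$$
The same holds for $\beta_j^*$ and $\theta^*$. We have
$\frac qt\frac{dt}{dq}=1+24q+24q^2+96q^3+24q^4+144q^5+\cdots$, and
\begin{align*}
G_3&=1+80q+3028q^2+75776q^3+\cdots,\\
G_4&=1+56q+1384q^2+23136q^3+300160q^4+\cdots,\\
G_5&=1+32q+316q^2+3328q^3+23394q^4+167936q^5+\cdots.
\end{align*}
Thus $\beta_3=75776=16\cdot4736$ and $\beta_4=300160+\kappa$. The two equations $(**)$ are
(i) and (ii).
\eop

\begin{thm}\label{optimal}
The least determinant of an even lattice of level 2, rank 64 and minimum norm at
least 8 is $2^{12}$.
\end{thm}
\pf
Since $4736\cdot2^5=151552<167936$, \refpp{theta}(i) forces $s\ge6$. The lattice $K$
has $s=6$.
\eop

\begin{coro}\label{kiss}
The kissing number of $K$ is $311389056$, and $K^*$ has exactly $4224$ vectors of
norm 4.
\end{coro}
\pf
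By \refpp{dual}, $n_1=n_2=n_3=n_5=0$. Now \refpp{theta}(i) gives $n_4=4224$, and
\refpp{theta}(ii) gives $\kappa=1024\cdot304384-300160$.
\eop

\begin{rem}
The kissing number of $Ne_{64}$ is $138458880$ \cite{cat}. Larger kissing
configurations than that of $K$ are known in dimension 64 \cite{ers}, but they are
not lattice configurations.
\end{rem}

\begin{coro}\label{extremal}
The lattice $K$ has index 64 in an even unimodular lattice of minimum norm 6.
\end{coro}
\pf
Call a coset in $K^*/K$ {\it short} if it contains a vector of norm 4. A short coset is
nonzero and singular. It contains at least 128 vectors of norm 4, by \refpp{gap}(i)
and \refpp{dual}. So there are at most $4224/128=33$ short cosets. By Witt's theorem,
each lies in the fraction $63/2079=1/33$ of the maximal totally singular subspaces
of $K^*/K$.

Suppose that every such subspace contains a short coset. Then there are exactly 33
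short cosets and no subspace contains two, so no two are orthogonal. Their Gram
matrix over $\FF_2$ has 0 on the diagonal and 1 elsewhere. It has rank 32, which is
impossible in dimension 12.

So some maximal totally singular subspace contains no short coset. Its preimage in
$K^*$ is even and unimodular, with minimum norm at least 6. The extremal bound in
rank 64 is 6 \cite{cs}.
\eop

\section{Some neighboring dimensions}

\begin{thm}\label{near}
(i) For $1\le r\le4$, there is a lattice of rank $64-r$ with center density at least
$2^{26-3r/2}$.

(ii) There is a periodic packing in dimension 65 with center density $2^{53/2}$.
\end{thm}
\pf
(i) By \refpp{kiss} and \refpp{gap}(i), $K^*$ contains $r$ mutually orthogonal vectors of
norm 4. Let $U$ be their real span. The lattice $K\cap U^\perp$ has minimum norm at
least 8, and its determinant is $\det(K)\det(K^*\cap U)\le2^{12}4^r$.

(ii) The space $K^*/K$ contains an anisotropic plane. Take three distinct cosets
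$C_0,C_1,C_2$ in it. The difference of two vectors from different $C_i$ has odd norm,
so has norm at least 7 \refpp{dual}. Consider the points $(v,m)\in\RR^{64}\times\ZZ$ with
$v\in C_{m\bmod3}$. Two of them have squared distance at least $7+1$ if their heights
are incongruent modulo 3, and at least $\min\{8,9\}$ otherwise. There is one point per
volume $2^6$, so the center density is $2^{65/2}/2^6$.
\eop

\begin{rem}
We compare these with cross-sections of the earlier packings. The dual of $Ne_{64}$ has
minimum norm 4. By the known values of Hermite's constant \cite{cs}, its sublattices of
rank $1,2,3,4$ have determinant at least $4,12,32,64$. Likewise, a rank 7 sublattice of an
extremal even unimodular lattice of rank 72 has determinant at least $2^{15}$. This gives
the upper bounds in the last row below, for cross-sections of $Ne_{64}$ in dimensions 60
to 63 and of the rank 72 lattice in dimension 65, with spheres of unchanged radius.
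The entries are $\log_2\delta$.
$$\begin{array}{l|ccccc}
\hbox{dimension}&60&61&62&63&65\\ \hline
\hbox{from \refpp{near}}&20&21.5&23&24.5&26.5\\
\hbox{cross-sections, at most}&19.19&20.49&21.99&23.57&25
\end{array}$$
\end{rem}

\section{Appendix: uniqueness of the spin module}

The following is a version of a standard fact about Clifford algebras \cite{chev}.

\begin{lem}\label{unique}
Let $V'$ be a 12-dimensional $\FF_2$-space with a nondegenerate quadratic form $N$ of
plus type. Let $S'=S'_0\oplus S'_1$ be a 64-dimensional $\FF_2$-space with a nonzero
quadratic form $Q'$. Suppose that a bilinear product $V'\times S'\to S'$ satisfies
$$V'\cdot S'_\ep\subseteq S'_{\ep+1},\qquad z\cdot(z\cdot x)=N(z)x,\qquad
Q'(z\cdot x)=N(z)Q'(x).$$
Then there are linear isomorphisms $V\to V'$ and $S\to S'$ which respect the products,
take $Q$ to $Q'$, and take $S_0,S_1$ to $S'_0,S'_1$ in some order.
\end{lem}
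\pf
Choose a basis $X'_1,\dots,X'_6,Z'_1,\dots,Z'_6$ of $V'$ in which
$N(\sum\lambda_iX'_i+\sum\nu_iZ'_i)=\sum\lambda_i\nu_i$. As operators on $S'$, these elements
have square 0 and commute, except that $X'_iZ'_i+Z'_iX'_i=1$. Start with a nonzero
vector of $S'_0$ or $S'_1$, and apply each $X'_i$ in turn unless the result would be 0. We
obtain a nonzero vector $s'$ of $S'_0$ or $S'_1$ which is annihilated by every $X'_i$.

Put $s'_I:=(\prod_{i\in I}Z'_i)s'$. The $X'_i$ and $Z'_i$ act on the $s'_I$ by the formulas of
\refpp{clifford}(iii). If there were a linear relation among the $s'_I$, we could take a
largest set $I$ occurring in it and apply $\prod_{i\in I}X'_i$ to get $s'=0$. So the $s'_I$
are a basis. The maps $\bar X_i\mapsto X'_i$, $\bar Z_i\mapsto Z'_i$, $s_I\mapsto s'_I$ respect the
products and the decompositions.

The form $Q'$ vanishes on $X'_iS'$ and on $Z'_iS'$. These spaces are spanned by the $s'_I$
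with $i\notin I$ and with $i\in I$, respectively. So each $s'_I$ is singular, and $s'_I$ is
orthogonal to $s'_J$ unless $J=I^c$. The operator $X'_i+Z'_i$ preserves $Q'$ and takes $s'_I$
to $s'_{I\triangle\{i\}}$. Hence all complementary pairs have the same inner product. It is 1
because $Q'\ne0$. Thus $Q$ corresponds to $Q'$.
\eop

\section{Appendix: the field of order 32}

\begin{nota}\label{f32}
Let $\alpha^5=\alpha^2+1$. For use in \refpp{regular}, we list each $k$ together with the
coefficients of $\alpha^k$ in the basis $\alpha^4,\alpha^3,\alpha^2,\alpha,1$.
$$\begin{array}{rc|rc|rc|rc}
0&00001&8&01101&16&11011&24&11110\\
1&00010&9&11010&17&10011&25&11001\\
2&00100&10&10001&18&00011&26&10111\\
3&01000&11&00111&19&00110&27&01011\\
4&10000&12&01110&20&01100&28&10110\\
5&00101&13&11100&21&11000&29&01001\\
6&01010&14&11101&22&10101&30&10010\\
7&10100&15&11111&23&01111&&
\end{array}$$
\end{nota}

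\end{document}
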